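# Weyl sums and the affine group: beyond the bounds of Weyl, Hua and Vinogradov

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new way to pass from Vinogradov's mean value theorem to estimates for classical Weyl sums. It improves the minor arc exponent in every degree $k\ge5$, including Weyl's exponent $1/16$ for fifth powers, and asymptotically doubles the exponent $1/(k(k-1))$. For cubes it lowers Hua's sixth moment exponent from $7/2$ to $41/12$, and gives a power saving in the asymptotic formula for eight cubes. We also obtain the asymptotic formula in Waring's problem for 13 fourth powers, 21 fifth powers, and $k^2-3k+O(\sqrt k)$ $k$th powers.

## 1. Introduction

Let $k\ge3$, $K=k(k+1)$, $e(z)=e^{2\pi iz}$, and
$$f(\alpha)=f_k(\alpha)=\sum_{1\le x\le P}e(\alpha x^k).$$
Let $\mathcal R(Y,\eta)$ be the set of real $\theta$ with $\|q\theta\|\le\eta$ for some integer $1\le q\le Y$. Put $\mathfrak M(Q)=\mathcal R(Q,QP^{-k})$ and let $\mathfrak m(Q)$ be its complement. The classical minor arcs are $\mathfrak m=\mathfrak m(P)$. Integrals and measures of these sets are taken in $\mathbb T=\mathbb R/\mathbb Z$.

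Let $R_{s,k}(N)$ count the representations of $N$ as a sum of $s$ positive $k$th powers, and let $\mathfrak S_{s,k}(N)$ be the usual singular series. Let $\widetilde G(k)$ be the least $s_0$ such that, for all $s\ge s_0$,
$$R_{s,k}(N)=M_{s,k}(N)+o(N^{s/k-1}),\qquad M_{s,k}(N)=\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\mathfrak S_{s,k}(N)N^{s/k-1}.$$

### Previous results

Boklan and Wooley [2] sought the strongest bounds for $\sup_{\mathfrak m}|f|$ and $\widetilde G(k)$ that can be extracted from Vinogradov's mean value theorem. The optimal form of that theorem has since been proved by Wooley [16, 17] and by Bourgain, Demeter and Guth [4]. To our knowledge the records are as follows.

* **Pointwise bounds.** One has $\sup_{\mathfrak m}|f|\ll P^{1-\sigma+\varepsilon}$ with $1/\sigma=\min\{2^{k-1},k(k-1)\}$; see [3, Theorems 4 and 5] and the recent account [10]. For $k\le5$ this is Weyl's exponent. For $k\ge6$, Heath-Brown [8] obtained $1/\sigma=3\cdot2^{k-3}$ for denominators between $P^3$ and $P^{k-3}$.
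* **Mean values.** Wooley's method [15] gives $\int_{\mathfrak m}|f|^K\ll P^{k^2-1+\varepsilon}$. This leads to $\widetilde G(k)\le k^2-k+O(\sqrt k)$ and to the values tabulated below [3, 17].
* **Cubes.** Hua's lemma of 1938 [11] gives $\int_0^1|f_3|^6\ll P^{7/2+\varepsilon}$. Vaughan [13] proved $\widetilde G(3)\le8$, saving a power of $\log N$ (see also [1]). No unconditional power improvement of either result was known.

Much more is known for variables with prescribed factorisations. In particular, Chow and Dietmann [5] recently proved $G(k)\ll k$. Such results give lower bounds for $R_{s,k}(N)$, but do not give the asymptotic formula or bounds for $f$.

### New results

**Theorem 1.** Let $\kappa=4/3$ if $k=3$, and $\kappa=3/2$ if $k\ge4$. Then
$$\int_{\mathfrak m}|f_k(\alpha)|^{k(k+1)}\,d\alpha\ll P^{k^2-\kappa+\varepsilon}.$$

**Theorem 2.** One has
$$\int_0^1|f_3(\alpha)|^6\,d\alpha\ll P^{41/12+\varepsilon},\qquad R_{8,3}(N)=M_{8,3}(N)+O(N^{5/3-1/18+\varepsilon}).$$

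**Theorem 3.** One has $\widetilde G(k)\le k^2-3k+O(\sqrt k)$, and the following upper bounds for $\widetilde G(k)$ hold.

| $k$ | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|
| previous | 15 | 23 | 34 | 47 | 61 | 78 | 97 |
| **new** | **13** | **21** | **31** | **43** | **57** | **73** | **92** |

**Theorem 4.** One has $\sup_{\mathfrak m}|f_k|\ll P^{1-\sigma(k)+\varepsilon}$, where
$$\sigma(5)=\frac{13}{200},\qquad\sigma(6)=\frac{17}{410},\qquad\sigma(k)=\frac{2(k-1)}{k^2(k+1)}\quad(k\ge7).$$

This improves the record for every $k\ge5$, and $\sigma(k)\sim2/k^2$. There is a similar result for arbitrary polynomials.

**Theorem 5.** Let $\phi\in\mathbb R[x]$ have degree $k\ge3$ and leading coefficient $\alpha$, and put $S=\sum_{1\le x\le P}e(\phi(x))$. Fix $\lambda$, and suppose that
$$|\alpha-a/q|\le q^{-2},\qquad(a,q)=1,\qquad P^\lambda\le q\le P^{k-\lambda}.$$

(a) If $1<\lambda\le2-3/(k+1)$, then $S\ll P^{1-\lambda/(k(k+1))+\varepsilon}$.

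(b) If $7/4\le\lambda\le2$, then $S\ll P^{1-(\lambda+5/4)/48+\varepsilon}$ for $k=5$, and $S\ll P^{1-(\lambda+7/5)/80+\varepsilon}$ for $k=6$.

We do not improve the pointwise exponents for $k=3,4$, and we do not reach the asymptotic formula for seven cubes.

### The method

If $\phi$ has a large exponential sum, then on average so do the polynomials $y\mapsto\phi(n+dy)$ with $n\le P$ and $d\asymp D$. Vinogradov's theorem limits the number of essentially different polynomials with a given normalised sum, and the limit is almost independent of the length. Translations supply $P$ polynomials. We show that translations and dilations together supply about $PD$ different ones.

Mordell [12] used the affine group in this way for complete sums. Shifts by products go back to Vinogradov, and Ford [7] used residue classes to relate moments of $f$ to Vinogradov's integral. For $D=1$ our mean value argument is essentially Wooley's [15]. The new ingredients are the spacing results (Lemmas 4 and 5), the choice of moduli (Lemma 2), and their combination with orthogonality in §6.

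Throughout, $P$ is large and $\varepsilon>0$ is arbitrary, and may change from line to line. Implied constants may depend on $k$, $\varepsilon$ and parameters declared fixed, but never on the coefficients of a polynomial.

## 2. Quoted results

**Vinogradov's mean value theorem** [4, 16, 17]. For $l\ge1$ and $H\ge1$,
$$\int_{\mathbb T^l}\Big|\sum_{|y|\le H}e(\beta_1y+\dots+\beta_ly^l)\Big|^{l(l+1)}d\boldsymbol\beta\ll H^{l(l+1)/2+\varepsilon}.\tag{1}$$

**Hua's lemma and Bourgain's variant** ([14, Lemma 2.5], [3, Theorem 10], [17, §14]). For $1\le l\le k$ and $t\in\{2^l,l(l+1)\}$,
$$\int_0^1|f|^t\,d\alpha\ll P^{t-l+\varepsilon}.\tag{2}$$

**Vaughan's approximation** [14, Theorems 4.1, 4.2 and 7.3]. For $(a,q)=1$ put $Z=q+P^k|q\alpha-a|$ and
$$V=\frac1q\sum_{x=1}^qe(ax^k/q)\int_0^Pe((\alpha-a/q)z^k)\,dz.$$
Then
$$f(\alpha)=V+O(Z^{1/2+\varepsilon}),\qquad V\ll PZ^{-1/k}.\tag{3}$$

The set $\mathfrak M(2Q)\setminus\mathfrak M(Q)$ has measure $O(Q^2P^{-k})$, and on it we can take $Q<Z\le4Q$. So, as in [2], for $P\le Q\le P^2$ and fixed $s\ge2k$ we have
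$$\sup_{\mathfrak m\setminus\mathfrak m(Q)}|f|\ll P^{1-1/k}+Q^{1/2+\varepsilon},\tag{4}$$
$$\int_{\mathfrak m\setminus\mathfrak m(Q)}|f|^s\,d\alpha\ll P^{\varepsilon-k}\big(P^{s+2-s/k}+Q^{2+s/2}\big).\tag{5}$$

## 3. Boxes and progressions

In this section any degree $k\ge1$ is allowed. For $H\ge2$ and $\boldsymbol\beta\in\mathbb T^k$ define
$$W(\boldsymbol\beta)=\frac1H\max_I\Big|\sum_{y\in I}e(\beta_1y+\dots+\beta_ky^k)\Big|,$$
where $I$ runs over subintervals of $[-H,H]$. Partition $\mathbb T^k$ into *boxes* whose $i$th side has length $1/\lceil H^i\rceil$. For a box $B$ put $W(B)=\sup_BW$. Two points *collide* if they lie in the same box.

**Lemma 1.** (i) $\sum_BW(B)^K\ll H^\varepsilon$.

(ii) Suppose that a family $(\boldsymbol\beta_\omega)$ has $O(M)$ members and $O(M^2/T)$ colliding ordered pairs, diagonal pairs included. Then $\sum_\omega W(\boldsymbol\beta_\omega)\ll MH^\varepsilon T^{-1/K}$.

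*Proof.* Let $g(\boldsymbol\beta)$ be the sum over all $|y|\le H$. Detecting $I$ by Fourier inversion gives
$$HW(\boldsymbol\beta)\ll\int_0^1|g(\beta_1+\gamma,\beta_2,\dots,\beta_k)|\min(H,\|\gamma\|^{-1})\,d\gamma.$$
By Minkowski's inequality and (1), $\int W^K\ll H^{-K/2+\varepsilon}$. Partial summation shows that $W(B)\ll W(\boldsymbol\beta)$ for every $\boldsymbol\beta\in B$. Each box has volume $\asymp H^{-K/2}$, so (i) follows.

If $\mu(B)$ members of the family lie in $B$, then Hölder's inequality gives
$$\sum_B\mu(B)W(B)\le\Big(\sum_B\mu(B)\Big)^{1-2/K}\Big(\sum_B\mu(B)^2\Big)^{1/K}\Big(\sum_BW(B)^K\Big)^{1/K}.$$
This proves (ii). ∎

This lemma is standard; compare [9].

Now fix $0<\rho<1$ and an integer $r\ge1$. Put
$$D=P^\rho,\qquad H=P/D,\qquad U=D^{1/r},\qquad X=CPD,$$
where $C=C(k,r)$ is a sufficiently large constant. Let $\mathcal D$ be the set of products of $r$ distinct primes from $(U,2U]$. Its elements lie in $(D,2^rD]$, and $DP^{-\varepsilon}\ll|\mathcal D|\ll D$. From now on $d,d'$ denote elements of $\mathcal D$, and $n,n'$ denote integers in $[1,P]$.

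For a polynomial $\phi$ of degree at most $k$, let $\boldsymbol\beta(\phi;n,d)\in\mathbb T^k$ be the vector of coefficients of $y,\dots,y^k$ in $\phi(n+dy)$. For any interval $J\subset[1,P]$, the substitution $x=n+dy$ gives
$$\Big|\sum_{x\in J,\ x\equiv n\ (\mathrm{mod}\ d)}e(\phi(x))\Big|\le HW(\boldsymbol\beta(\phi;n,d)).\tag{6}$$
Each class modulo $d$ has $\gg H$ representatives $n$. Hence, for every $d$,
$$\sum_{x\in J}e(\phi(x))\ll\sum_nW(\boldsymbol\beta(\phi;n,d)).\tag{7}$$

## 4. Choosing the moduli

We need multiplication by $d^j$ to preserve the absence of good rational approximations. We prove this one prime at a time, which is why $d$ is built from small primes.

**Lemma 2.** Fix $j\ge1$. Suppose that $1\le Y\le P^2$, $\eta>0$ and $2Y\eta(2UD)^j<1$. If $\theta\notin\mathcal R(Y,\eta)$, then $\theta d^j\notin\mathcal R(Y,\eta D^j)$ for at least three quarters of the $d\in\mathcal D$.

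*Proof.* Let $0\le i<r$ and $\vartheta\notin\mathcal R(Y,\eta U^{ij})$. Call a prime $p\in(U,2U]$ *bad* if $\vartheta p^j\in\mathcal R(Y,\eta U^{(i+1)j})$. We claim that there are $O(1)$ bad primes.

For each bad $p$ choose integers $1\le q_p\le Y$ and $a_p$ with $|q_pp^j\vartheta-a_p|\le\eta U^{(i+1)j}$. For two bad primes $p,p'$,
$$|a_pq_{p'}p'^j-a_{p'}q_pp^j|\le2Y(2U)^j\eta D^j<1.$$
Thus all the fractions $a_p/(q_pp^j)$ equal one reduced fraction $a/q$, with $q\le Y(2U)^j$. If a bad prime $p$ did not divide $q$, we would have $q\mid q_p$ and $|q\vartheta-a|\le\eta U^{ij}$, contrary to hypothesis. So every bad prime divides $q$. Since $U=P^{\rho/r}$, the claim follows.

Apply the claim successively to $\vartheta=\theta(p_1\cdots p_i)^j$. If $(U,2U]$ contains $\Pi$ primes, then only $O(\Pi^{r-1})$ tuples $(p_1,\dots,p_r)$ meet a bad prime at some step. Since $|\mathcal D|=\binom\Pi r$, the lemma follows. ∎

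Call the pair $(\theta,d)$ **$j$-good** if $\theta d^j\notin\mathcal R(X,XD^jP^{-k})$. Taking $Y=X$ and $\eta=XP^{-k}$ gives the following.

**Corollary.** Suppose that
$$\rho\,(j+2+j/r)<k-2.\tag{8}$$
If $\theta\in\mathfrak m(X)$, then $(\theta,d)$ is $j$-good for at least three quarters of the $d\in\mathcal D$.

## 5. Spacing for monomials

For $\phi(x)=\alpha x^k$ write $\boldsymbol\beta(\alpha;n,d)$ in place of $\boldsymbol\beta(\phi;n,d)$. Its $i$th coordinate is $\binom ki\alpha n^{k-i}d^i$. We shall see that the box containing this point determines $n/d$, even when $\alpha$ is unknown.

**Lemma 3.** Let $u,v$ be coprime positive integers with $u\le vH$. Let $1\le j\le l$ and $2Av<H^j$. If $\|\theta u^{l-i}v^i\|\le AH^{-i}$ for $j\le i\le l$, then $\|\theta v^j\|\le AH^{-l}v^{j-l}$.

*Proof.* We prove $\|\theta v^i\|\le AH^{-l}v^{i-l}$ by downward induction on $i$. The case $i=l$ is given. For $j\le i<l$, choose integers $a,b$ with
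$$|\theta v^{i+1}-a|\le AH^{-l}v^{i+1-l},\qquad|\theta u^{l-i}v^i-b|\le AH^{-i}.$$
Then $|au^{l-i}-bv|\le2AvH^{-i}<1$. Hence $au^{l-i}=bv$, and so $v\mid a$. Dividing the first inequality by $v$ completes the step. ∎

**Lemma 4.** Suppose that $\boldsymbol\beta(\alpha;n,d)$ and $\boldsymbol\beta(\alpha';n',d')$ collide. Write $n/d=u/v$ in lowest terms.

(i) Let $1\le j\le k-2$ and $2\rho<j(1-\rho)$. Assume either that $j=k-2$ or that $(n,d)=(n',d')=1$. If $(\alpha,d)$ and $(\alpha',d')$ are both $j$-good, then $n/d=n'/d'$.

(ii) Let $1\le m\le k$ and $\rho<m(1-\rho)$. If $n=n'$ and $d=d'$, then
$$\|k!\,(d/v)^kv^m(\alpha-\alpha')\|\le k!\,H^{-k}v^{m-k}.$$

*Proof.* Put $g=d/v$ and write $n'/d'=u'/v'$ in lowest terms. Note that $u\le vH$ and $u'\le v'H$. Put
$$w_i=k!\,\alpha n^{k-i}d^i=k!\,\alpha g^ku^{k-i}v^i,\qquad w_i'=k!\,\alpha'n'^{k-i}d'^i.$$
The collision gives $\|w_i-w_i'\|\le k!H^{-i}$ for $1\le i\le k$. Part (ii) is Lemma 3 with $l=k$, $j=m$, $A=k!$ and $\theta=k!g^k(\alpha-\alpha')$.

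For (i), we may assume by symmetry that $v'\le v$. Since $u'w'_{i+1}-v'w'_i=0$, we can eliminate $\alpha'$:
$$\|u'w_{i+1}-v'w_i\|\le k!(u'H^{-i-1}+v'H^{-i})\le2\,k!\,vH^{-i}\qquad(1\le i\le k-1).$$
Put $\Delta=u'v-uv'$ and $\theta=k!\,\alpha g^k\Delta$. Then $|\Delta|\le v^2H$ and
$$u'w_{i+1}-v'w_i=\theta u^{k-1-i}v^i.$$
As $D^2=o(H^j)$, Lemma 3 applies with $l=k-1$ and $A=2\,k!\,v$. With $q=k!\,g^{k-j}|\Delta|$, it gives
$$\|q\alpha d^j\|=\|\theta v^j\|\le2\,k!\,H^{1-k}v^{j+2-k}.$$
Whether $j=k-2$ or $g=1$, we obtain
$$q\le k!\,d^2H\le X,\qquad\|q\alpha d^j\|\le2\,k!\,H^{1-k}D^{j+2-k}\le XD^jP^{-k}.$$
Since $(\alpha,d)$ is $j$-good, this forces $q=0$. Thus $\Delta=0$. ∎

## 6. Proof of Theorem 1

Fix $0<\rho<\kappa-1=\min\{1/2,1-2/k\}$. Take $j=k-2$, and take $r$ large enough for (8) to hold. Lemma 4(i) then applies, as does Lemma 4(ii) with $m=1$.

Let $\mathfrak n_d$ be the set of $\alpha$ for which $(\alpha,d)$ is $(k-2)$-good. Since $k\ge3$, this set is invariant under translation by $1/d$. By the Corollary,
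$$|\mathcal D|\int_{\mathfrak m(X)}|f|^K\,d\alpha\ll\sum_d\int_{\mathfrak n_d}|f|^K\,d\alpha.\tag{9}$$

**Step 1: orthogonality.** Fix $d$. Let $f_\xi$ be the part of $f$ with $x\equiv\xi\pmod d$. For $v\mid d$, let $\Xi_v$ be the set of classes $\xi$ with $(\xi,d)=d/v$, and put $F_v=\sum_{\xi\in\Xi_v}f_\xi$. Thus $f$ is the sum of the $2^r$ functions $F_v$.

Since $d$ is squarefree, $\Xi_v$ maps bijectively to the reduced classes modulo $v$. So the map $\xi\mapsto\xi^k\bmod v$ is at most $k^r$-to-one on $\Xi_v$. Also $f_\xi(\alpha+b/v)=e(b\xi^k/v)f_\xi(\alpha)$. Orthogonality therefore gives
$$\sum_{b=1}^v|F_v(\alpha+b/v)|^2\le k^rv\sum_{\xi\in\Xi_v}|f_\xi(\alpha)|^2.$$
By the invariance of $\mathfrak n_d$ and Hölder's inequality,
$$\int_{\mathfrak n_d}|F_v|^K=\frac1v\int_{\mathfrak n_d}\sum_{b=1}^v|F_v(\alpha+b/v)|^K\ll\frac1v\int_{\mathfrak n_d}\Big(v\sum_{\xi\in\Xi_v}|f_\xi|^2\Big)^{K/2}\le v^{K-2}\sum_{\xi\in\Xi_v}\int_{\mathfrak n_d}|f_\xi|^K.$$
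Now apply (6) and average over the $\gg H$ representatives $n$ of each class. Writing $v(n,d)$ for the reduced denominator of $n/d$, we get
$$\int_{\mathfrak n_d}|f|^K\,d\alpha\ll H^{K-1}\sum_nv(n,d)^{K-2}\int_{\mathfrak n_d}W(\boldsymbol\beta(\alpha;n,d))^K\,d\alpha.\tag{10}$$

**Step 2: spacing.** For a box $B$ let
$$E(B,n,d)=\{\alpha\in\mathfrak n_d:\boldsymbol\beta(\alpha;n,d)\in B\}.$$
By Lemma 4(i), all pairs $(n,d)$ for which this set is nonempty have the same reduced ratio $u/v$. There are $O(D/v)$ such pairs. By Lemma 4(ii), each of the sets has measure $O(H^{-k}v^{1-k})$, because multiplication by a nonzero integer preserves measure on $\mathbb T$. Hence, for every $B$,
$$\sum_{n,d}v(n,d)^{K-2}\operatorname{meas}E(B,n,d)\ll DH^{-k}v^{K-k-2}\ll H^{-k}D^{K-k-1}.$$
Summing (10) over $d$ and using Lemma 1(i), we find that
$$\sum_d\int_{\mathfrak n_d}|f|^K\,d\alpha\ll(HD)^{K-k-1}\sum_BW(B)^K\ll P^{k^2-1+\varepsilon}.$$
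By (9), $\int_{\mathfrak m(X)}|f|^K\ll P^{k^2-1-\rho+\varepsilon}$.

**Step 3: the remaining arcs.** Since $X\le P^\kappa$, (5) gives
$$\int_{\mathfrak m\setminus\mathfrak m(X)}|f|^K\,d\alpha\ll P^{k^2-k+1+\varepsilon}+P^{\kappa(2+K/2)-k+\varepsilon}\ll P^{k^2-\kappa+\varepsilon}.$$
The last step uses $\kappa\le2K/(K+6)$, which holds for all $k\ge3$, with equality for $k=3$. Taking $\rho$ close to $\kappa-1$ completes the proof. ∎

## 7. Proofs of Theorems 2 and 3

### Major arcs and interpolation

Fix an integer $s\ge2k+1$ and let $P=N^{1/k}$. The arcs making up $\mathfrak M(P)$ are disjoint. On them $Z\le2P$, and (3) gives $f^s-V^s\ll Z^{1/2+\varepsilon}(PZ^{-1/k})^{s-1}$.

The triples $(q,a\bmod q,\alpha)$ with $Z\le Q$ have total measure $O(Q^2P^{-k})$. Summing dyadically, we see that replacing $f^s$ by $V^s$ costs $O(P^{s-k-1/2+\varepsilon})$. Extending to all $q$ and all real $\alpha-a/q$ adds only triples with $Z>P$, and costs $O(P^{s-k+2-s/k})$. The completed expression is $M_{s,k}(N)$, by the classical evaluation of the singular integral [6, Chapter 4]. Thus
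$$R_{s,k}(N)-M_{s,k}(N)\ll P^{s-k+\varepsilon}(P^{-1/2}+P^{2-s/k})+\int_{\mathfrak m}|f|^s\,d\alpha.\tag{11}$$

Take $l<k$ and $t<K$ as in (2). For $t\le s\le K$, Theorem 1 and Hölder's inequality give
$$\int_{\mathfrak m}|f|^s\,d\alpha\ll P^{s-\Lambda+\varepsilon},\qquad\Lambda=l+(k+\kappa-l)\frac{s-t}{K-t}.\tag{12}$$

### Cubes

With $k=3$ and $(l,t)=(2,4)$, (12) gives
$$\int_{\mathfrak m}|f_3|^6\ll P^{41/12+\varepsilon},\qquad\int_{\mathfrak m}|f_3|^8\ll P^{29/6+\varepsilon}.$$
By (3) and dyadic summation, $\int_{\mathfrak M(P)}|f_3|^6\ll P^{3+\varepsilon}$. Together with (11), this proves Theorem 2. ∎

### The table

In (12) we have $\Lambda>k$ as soon as
$$s>t+\frac{(k-l)(K-t)}{k+\kappa-l}.$$
Take $(l,t)=(3,8)$ for $k=4,5,6$, and $(l,t)=(4,16)$ for $k=7,\dots,10$. The right side equals
$$\frac{64}5,\quad\frac{144}7,\quad\frac{92}3,\quad\frac{128}3,\quad\frac{624}{11},\quad\frac{948}{13},\quad\frac{456}5$$
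respectively. A bound $\int_{\mathfrak m}|f|^s=o(P^{s-k})$ persists when $s$ increases, since $|f|\le P$. So (11) proves the table.

### Large $k$

Here we take $D$ close to $P$. Orthogonality is replaced by a Gram matrix bound for the number of large values in a coset, a device also used by Chow and Dietmann [5].

Let $k$ be large, and set
$$m=\lfloor\sqrt k/2\rfloor,\qquad\rho=1-1/m,\qquad r=1,\qquad j=2m.$$
Then $H=P^{1/m}$ and each $d$ is prime. Condition (8) and the conditions on $\rho$ in Lemma 4 all hold.

We first show that
$$f(b/d^i)\ll P^{1-1/m^2+\varepsilon}\qquad(1\le i\le m,\ d\nmid b).\tag{13}$$
For $i=1$, the bound for Gauss sums gives $f(b/d)\ll Pd^{-1/2}+d$, which suffices.

For $i\ge2$, the coordinates $i,\dots,k$ of $\boldsymbol\beta(b/d^i;n,d)$ vanish modulo 1, and coordinate $i-1$ is $b\binom k{i-1}n^{k-i+1}/d$. This takes each value modulo 1 for $O(H)$ integers $n$. As $H^{i-1}\le D$, it lies in a given interval of length $H^{1-i}$ for $O(PH^{1-i})$ integers $n$. Now (7) and Lemma 1(ii), in degree $i-1$ with $M=P$ and $T=H^{i-1}$, give $f(b/d^i)\ll P^{1+\varepsilon}H^{-1/i}$. This proves (13).

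For $P^{-1/k}\le\delta\le1$ let $\mathcal A_\delta=\{\alpha\in\mathfrak m(X):|f(\alpha)|>\delta P\}$. Suppose that $\alpha_1,\dots,\alpha_R\in\mathcal A_\delta$ are distinct modulo 1 and lie in one coset of $d^{-m}\mathbb Z$. Choose $c_a$ of modulus 1 with $c_af(\alpha_a)=|f(\alpha_a)|$. By Cauchy's inequality, (13), and $m^{-2}\ge4/k$,
$$(R\delta P)^2\le P\sum_{x\le P}\Big|\sum_ac_ae(\alpha_ax^k)\Big|^2\le RP^2+O(R^2P^{2-4/k+\varepsilon}).$$
Hence $R\le2\delta^{-2}$.

Fix $n,d$ with $d\nmid n$, and fix a box $B$. By Lemma 4(ii), the $\alpha$ with $\boldsymbol\beta(\alpha;n,d)\in B$ lie in $k!$ translates of $d^{-m}\mathbb Z+[-P^{-k},P^{-k}]$. Those belonging to $\mathcal A_\delta$ therefore have measure $O(\delta^{-2}P^{-k})$.

The multiples of $d$ contribute at most $H\le\delta P/2$ to $f$. So for $\alpha\in\mathcal A_\delta$, (6) and Hölder's inequality give
$$\delta^KP\ll\sum_{n:\,d\nmid n}W(\boldsymbol\beta(\alpha;n,d))^K.$$
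Sum this over the $d$ for which $(\alpha,d)$ is $j$-good, and integrate over $\mathcal A_\delta$. By Lemma 4(i), each box arises from at most one pair $(n,d)$. The Corollary and Lemma 1(i) now yield
$$\operatorname{meas}\mathcal A_\delta\ll\delta^{-K-2}P^{-k-2+1/m+\varepsilon}.\tag{14}$$

Put $s=K-4k+50m$ and $\delta_0=P^{-1/(2k-18m)}\ge P^{-1/k}$. We split $\int_{\mathfrak m}|f|^s$ into three parts, recalling that $k\sim4m^2$.

* By (14) and dyadic summation, $\mathcal A_{\delta_0}$ contributes $O(P^{s-k+E+\varepsilon})$, where
$$E=\frac{4k-50m+2}{2k-18m}-2+\frac1m=-\frac{3/4+o(1)}m<0.$$
* Where $|f|\le\delta_0P$, use (2) with $l=k-m$ and $t=l(l+1)$. The contribution is $O(P^{s-k+m+\varepsilon}\delta_0^{s-t})$. This is $o(P^{s-k})$, because $s-t=m(2k-(17+o(1))m)>m(2k-18m)$.
* By (5), $\mathfrak m\setminus\mathfrak m(X)$ contributes $\ll P^{s-k+\varepsilon}(P^{2-s/k}+P^{4-s/(2m)})=o(P^{s-k})$.

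By (11), $\widetilde G(k)\le s\le k^2-3k+25\sqrt k$ for large $k$. This proves Theorem 3. ∎

## 8. Pointwise bounds

### Proof of Theorem 4 for $k\ge7$

Fix $0<\rho<1-2/k$, take $j=k-2$, and choose $r$ so that (8) holds. Let $\alpha\in\mathfrak m(X)$. Consider the family of points $\boldsymbol\beta(\alpha;n,d)$ with $(\alpha,d)$ $j$-good.

By Lemma 4(i), the point indexed by $(n,d)$ collides with $O(\gcd(n,d))$ members of the family. Since $\sum_n\gcd(n,d)\le2^rP$, there are $O(PD)$ colliding pairs. By (7), the Corollary, and Lemma 1(ii) with $M=T=PD$,
$$|\mathcal D|\,|f(\alpha)|\ll(PD)^{1-1/K}P^\varepsilon.$$
Hence $f(\alpha)\ll P^{1-(1+\rho)/K+\varepsilon}$. On $\mathfrak m\setminus\mathfrak m(X)$, (4) gives $f\ll P^{1-1/k+\varepsilon}$. Now take $\rho$ close to $1-2/k$. ∎

### Spacing for general polynomials

**Lemma 5.** Let $\phi$ and $\psi$ have degree at most $k$, with coefficients of $x^k$ equal to $\theta$ and $\theta'$. Suppose that $(\theta,d)$ is $(k-1)$-good. Then the number of pairs $(n,n')$ for which $\boldsymbol\beta(\phi;n,d)$ and $\boldsymbol\beta(\psi;n',d')$ collide is $O(H\gcd(d,d'))$. It is zero unless $\|\theta d^k-\theta'd'^k\|\le H^{-k}$.

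*Proof.* The last assertion follows from the $k$th coordinate. Put $\mu=k\theta d^{k-1}$ and $\mu'=k\theta'd'^{k-1}$. If there is a collision, then $\|\mu d-\mu'd'\|\le kH^{-k}$.

The $(k-1)$th coordinates are $\mu n$ and $\mu'n'$, up to additive constants independent of $n,n'$. If both $(n,n')$ and $(n+t,n'+t')$ give collisions, it follows that $\|\mu t-\mu't'\|\le2H^{1-k}$. The identity
$$\mu(td'-t'd)=d'(\mu t-\mu't')-t'(\mu d-\mu'd')$$
shows that $q=k|td'-t'd|$ satisfies
$$q\ll PD,\qquad\|q\theta d^{k-1}\|\ll DH^{1-k}=PD\cdot D^{k-1}P^{-k}.$$
These implied constants depend only on $k$ and $r$. As $C$ is large, goodness forces $td'=t'd$. Thus $t$ determines $t'$ and is a multiple of $d/\gcd(d,d')$. Since $|t|\le P$, the bound follows. ∎

Under the hypothesis of Theorem 5, put $Q=P^\lambda/3$. Then $\alpha\in\mathfrak m(Q)$. Indeed, if $1\le t\le Q$ and $|t\alpha-b|\le QP^{-k}$, then $|ta-bq|\le t/q+qQP^{-k}<1$. This gives $q\mid t$, which is impossible.

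### Proof of Theorem 5(a)

Fix $0<\rho<\lambda-1\le(k-2)/(k+1)$. Choose $r$ so that (8) holds with $j=k-1$. Since $X\le Q$, we have $\alpha\in\mathfrak m(X)$.

Consider the points $\boldsymbol\beta(\phi;n,d)$ with $(\alpha,d)$ $(k-1)$-good. By Lemma 5, the number of colliding pairs is
$$\ll H\sum_{d,d'}\gcd(d,d')\ll HD^{2+\varepsilon}=PD^{1+\varepsilon}.$$
As before, (7), the Corollary and Lemma 1(ii) give $S\ll P^{1+\varepsilon}(PD)^{-1/K}$. Take $\rho$ close to $\lambda-1$. ∎

### Proof of Theorem 5(b)

As in [8], we difference before applying a mean value estimate. We need one standard counting bound. If $\theta\notin\mathcal R(Q,\eta_0)$, then for any real $\gamma$,
$$\#\{t\in\mathbb Z:|t|\le T,\ \|t\theta-\gamma\|\le\eta\}\ll T\eta+T/Q+\eta/\eta_0+1.\tag{15}$$
To see this, use Dirichlet's theorem to find coprime $a_0,q_0$ with $q_0\le1/\eta_0$ and $|q_0\theta-a_0|\le\eta_0$. Necessarily $q_0>Q$. Any $q_0$ consecutive integers contain $O(q_0\eta+1)$ solutions, and (15) follows.

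Put $l=k-2\in\{3,4\}$ and $L=l(l+1)$. We use §§3–4 and Lemma 5 **in degree $l$**. Fix $0<\rho<(l-2)/(l+1)$ and take $r$ large. It suffices to prove
$$|S|^4\ll P^{4+\varepsilon}(PDQ)^{-1/L},\tag{16}$$
since $1+\rho$ can be taken close to $5/4$ for $k=5$, and to $7/5$ for $k=6$.

Two Weyl differences [14, Lemma 2.3] give
$$|S|^4\ll P\sum_{|h_1|,|h_2|<P}|S_{\mathbf h}|.$$
Here $S_{\mathbf h}$ is the sum of $e(\phi_{\mathbf h}(x))$ over a subinterval of $[1,P]$. The polynomial $\phi_{\mathbf h}$ has degree at most $l$, and its coefficient of $x^l$ is $\theta_{\mathbf h}=k(k-1)h_1h_2\alpha$.

**Exceptional differences.** Call $\mathbf h$ *exceptional* if $\theta_{\mathbf h}\in\mathcal R(X,XP^{-l})$. This includes the $O(P)$ pairs with $h_1h_2=0$. For any other exceptional pair, $h_1h_2$ divides a nonzero integer $t\ll P^2X$ with $\|t\alpha\|\le XP^{-l}$.

Apply (15) with $\eta_0=QP^{-l-2}$, together with the divisor bound. Since $\lambda\ge7/4$, the number of exceptional pairs is
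$$\ll P+P^{2+\varepsilon}(X^2P^{-l}+X/Q)\ll P^{5/3}.$$
They contribute $O(P^{4-1/3})$ to $|S|^4$. This is acceptable in (16), because $(PDQ)^{1/L}\le P^{13/48}$.

**The other differences.** For non-exceptional $\mathbf h$, call $d$ *admissible* if $(\theta_{\mathbf h},d)$ is $(l-1)$-good and
$$\alpha d^l\notin\mathcal R(Q,QP^{-2}H^{-l}).\tag{17}$$
The first condition holds for three quarters of the $d$, by the Corollary. So does the second, by Lemma 2 with $Y=Q$, $\eta=QP^{-l-2}$ and $j=l$. That lemma applies because $P^{2-l}(UD)^l=o(1)$ for $r\ge l$. Hence at least half of the $d$ are admissible.

Consider the family $\boldsymbol\beta(\phi_{\mathbf h};n,d)$, with $\mathbf h$ non-exceptional and $d$ admissible. It has $O(P^3D)$ members. To count collisions, fix $\mathbf h,d,d'$, where $d'$ satisfies (17). By Lemma 5, a collision with a member indexed by $(\mathbf h',n',d')$ requires
$$\|t\alpha d'^l-\theta_{\mathbf h}d^l\|\le H^{-l},\qquad t=k(k-1)h_1'h_2'\ne0.$$
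Since $H^l\ge P^2\ge Q$, (15) and (17) allow $O(P^2/Q)$ values of $t$. Hence there are $O(P^{2+\varepsilon}/Q)$ choices of $\mathbf h'$. By Lemma 5 again, the total number of colliding pairs is
$$\ll P^2\cdot\frac{P^{2+\varepsilon}}Q\cdot H\sum_{d,d'}\gcd(d,d')\ll\frac{(P^3D)^2}{PDQ}P^\varepsilon.$$
Now (7) and Lemma 1(ii) give
$$|\mathcal D|\sum_{\mathbf h\ \text{non-exceptional}}|S_{\mathbf h}|\ll P^{3+\varepsilon}D(PDQ)^{-1/L}.$$
This proves (16), and hence Theorem 5. ∎

### Proof of Theorem 4 for $k=5,6$

Take $\lambda=2-2\sigma(k)$, which lies in $[7/4,2]$. By Dirichlet's theorem, every $\alpha\in\mathfrak m(P^\lambda)$ satisfies the hypothesis of Theorem 5. The saving in part (b) is then exactly $\sigma(k)$, since
$$\frac{2-2\sigma(5)+5/4}{48}=\frac{13}{200},\qquad\frac{2-2\sigma(6)+7/5}{80}=\frac{17}{410}.$$
On $\mathfrak m\setminus\mathfrak m(P^\lambda)$, (4) gives $f\ll P^{1-1/k}+P^{1-\sigma(k)+\varepsilon}$. ∎

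## References

1. K. D. Boklan, *A reduction technique in Waring's problem, I*, Acta Arith. 65 (1993).
2. K. D. Boklan and T. D. Wooley, *On Weyl sums for smaller exponents*, arXiv:1011.3426.
3. J. Bourgain, *On the Vinogradov mean value*, Proc. Steklov Inst. Math. 296 (2017); arXiv:1601.08173.
4. J. Bourgain, C. Demeter and L. Guth, *Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three*, Ann. of Math. 184 (2016).
5. S. Chow and R. Dietmann, *A linear bound in Waring's problem*, arXiv:2611.29821.
6. H. Davenport, *Analytic Methods for Diophantine Equations and Diophantine Inequalities*, 2nd ed., Cambridge, 2005.
7. K. B. Ford, *New estimates for mean values of Weyl sums*, Internat. Math. Res. Notices (1995).
8. D. R. Heath-Brown, *Weyl's inequality, Hua's inequality, and Waring's problem*, J. London Math. Soc. 38 (1988).
9. D. R. Heath-Brown, *A new $k$th derivative estimate for exponential sums via Vinogradov's mean value*, Proc. Steklov Inst. Math. 296 (2017).
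10. X. Hu, *Improved Weyl bounds on short intervals*, arXiv:2609.02478.
11. L.-K. Hua, *On Waring's problem*, Quart. J. Math. Oxford 9 (1938).
12. L. J. Mordell, *On a sum analogous to a Gauss's sum*, Quart. J. Math. Oxford 3 (1932).
13. R. C. Vaughan, *On Waring's problem for cubes*, J. Reine Angew. Math. 365 (1986).
14. R. C. Vaughan, *The Hardy–Littlewood Method*, 2nd ed., Cambridge, 1997.
15. T. D. Wooley, *The asymptotic formula in Waring's problem*, Internat. Math. Res. Notices (2012).
16. T. D. Wooley, *The cubic case of the main conjecture in Vinogradov's mean value theorem*, Adv. Math. 294 (2016).
17. T. D. Wooley, *Nested efficient congruencing and relatives of Vinogradov's mean value theorem*, Proc. London Math. Soc. 118 (2019).
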